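# Complete Kähler manifolds with nonnegative bisectional curvature: exhaustions, fundamental groups, and the uniformization of surfaces

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Write $BK$ for holomorphic bisectional curvature and "psh" for plurisubharmonic. Yau conjectured that a complete noncompact Kähler manifold with $BK>0$ is biholomorphic to $\mathbb C^n$. We study the semipositive form of this problem: if $BK\ge0$, is the universal cover biholomorphic to the product of some $\mathbb C^m$ and a compact Hermitian symmetric space? For compact manifolds this is Mok's theorem [Mo2].

**Previous results.**

* For $BK\ge0$, Ni and Tam [NT] split off the compact factor of the universal cover and found a strictly psh function on the remaining factor. They obtained psh *exhaustions* under extra hypotheses, such as maximal volume growth or nonnegative sectional curvature near infinity.
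* Liu [L2] proved that $BK\ge 0$ and maximal volume growth imply $M\cong\mathbb C^n$.
* Datar, Pingali and Seshadri uniformized surfaces of positive sectional curvature [DPS1]. They also proved that $\pi_1$ is finite when $BK>0$ [DPS2].
* Building on [DPS1], J. Wu [JW] uniformized surfaces with $BK>0$ that are simply connected at infinity and have a psh exhaustion with bounded gradient. He lists the existence of such an exhaustion as unresolved.
* The paper [DPS2] reports that OpenAI has announced a proof of Yau's conjecture for $BK>0$, and announces its authors' own proof in dimension two. I have not seen these proofs and do not use them. I claim no priority for their consequences when $BK>0$.

The usual passage from $BK\geq 0$ to $BK>0$ uses the Kähler–Ricci flow. The existence theorems I know for that flow require a curvature bound or noncollapsing. The results below assume neither, and to my knowledge they are new.

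**Theorem A.** *Let $M$ be a complete noncompact Kähler surface with $BK\ge0$. Then its universal cover $\widetilde M$ is biholomorphic to $\mathbb C^2$ or $\mathbb P^1\times\mathbb C$. If $\widetilde M$ has no flat de Rham factor, for instance if $\mathrm{Ric}>0$ at one point, then $M$ is simply connected.*

**Theorem B.** *Let $M$ be a complete Kähler manifold of any dimension with $BK\ge0$.*

1. *$M$ has a smooth psh exhaustion with bounded gradient.*
2. *$\widetilde M$ is biholomorphic to the product of a compact Hermitian symmetric space and a Stein manifold. If $M$ is noncompact and $\widetilde M$ is irreducible, then $M$ is Stein.*
3. *$\pi_1(M)$ is finitely generated and virtually abelian. It is finite if $\widetilde M$ has no flat factor.*

Theorem A settles the semipositive uniformization problem in dimension two. Theorem B(1) is the Kähler analogue of the Cheeger–Gromoll convex exhaustion. Theorem B(3) includes Milnor's finite generation conjecture for this class. I do not prove that the Stein factor is Euclidean in dimension at least three.

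**Method.** Esparza [E] proves that Kähler–Ricci shrinkers are simply connected as follows. They are algebraic and have finite fundamental group. A suitable Euler characteristic is multiplicative under finite covers, yet vanishing theorems make it equal to $1$ on every such cover.

We follow the same plan. There is no torus action here, so we use the topological Euler characteristic of an affine model. Most of the work goes into constructing that model, and the main new step is Proposition 5. The use of Lipschitz weights of finite Monge–Ampère mass comes from [DPS1, DPS2]. The algebraization follows ideas of Mok [Mo1] and Demailly [D3].

## 2. Tools

Manifolds are connected. Let $M$ be complete, noncompact and Kähler, of complex dimension $n$, with $BK\ge0$. Fix $p\in M$ and put $r=d(p,\cdot)$, $B_R=B(p,R)$, $dd^c=i\partial\bar\partial$ and $P_t=e^{t\Delta}$. Let $\square$ be the Hodge Laplacian. Products of currents are those of Bedford and Taylor [BT].

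**(T1) Riemannian estimates** [Li, CC]. Since $\mathrm{Ric}\ge0$, we have the following.

* Laplacian and volume comparison, and the Cheng–Yau gradient estimate.
* The Li–Yau Gaussian bounds and Harnack inequality.
* The lower bound $(4\pi t)^{-n}e^{-d^2/4t}$ for the heat kernel, and $\mathrm{Lip}(P_tu)\le \mathrm{Lip}(u)$.
* Cutoffs equal to $1$ on $B_R$ and supported in $B_{2R}$, with $|\nabla\chi|^2+|\Delta\chi|\le CR^{-2}$.
* The mean value inequality for subharmonic $w\ge0$:
$$\sup_{B(x,R)}w\le \frac{C}{\operatorname{vol}B(x,2R)}\int_{B(x,2R)}w .$$

**(T2) Three circles and Liouville** [L1]. For holomorphic $f$, the function $\log\sup_{B(x,R)}|f|$ is convex in $\log R$. A psh function on $M$ that is bounded above is constant.

**(T3) Heat flow** [NT, §§2–3]. Let $u$ be continuous and psh with $|u|\le Ce^{ar^2}$. Then $P_tu$ is psh for $0<t\le T(a)$. For all sufficiently small $t>0$, the kernel of $dd^cP_tu$ is a parallel distribution. Likewise, if $\alpha\ge0$ is a smooth compactly supported $(1,1)$-form, then $e^{-t\square}\alpha$ is semipositive with parallel kernel for small $t>0$.

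If $|u|\le Ce^{Cr}$, iteration shows that $P_tu$ is psh and increasing for all $t$. Now let $\psi\not\equiv-\infty$ be psh, with $e^\psi$ continuous and $\psi\le C(1+r)$. Truncating from below shows that $P_t\psi$ is psh and $P_t\psi\ge\psi$. It is finite and smooth by the Harnack inequality.

**(T4) Hörmander's estimate** [D1, Ch. VIII]. Put
$$H(\Psi)=\Big\{f\in\mathcal O(M):\int|f|^2e^{-\Psi}<\infty\Big\}.$$
For each coordinate ball $U\Subset M$ centred at $x$ there is a constant $A_U$ with the following property. Let $\Psi$ be smooth and psh, or a decreasing limit of such functions. Suppose that on $U$ it is bounded and $dd^c\Psi\ge A_U(\ell+1)\omega$. Then $H(\Psi)$ realizes every $\ell$-jet at $x$. Moreover, some $f$ with $f(x)=1$ satisfies $\int|f|^2e^{-\Psi}\le C_U\sup_Ue^{-\Psi}$.

This follows by adding a cut-off multiple of $\log|z|^2$ to the weight. Using two balls, one also separates points.

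Call $M$ **basic** if, in addition, $\widetilde M$ is irreducible as a Riemannian manifold. A basic manifold is not flat, so $\mathrm{Ric}\not\equiv0$. Covers of basic manifolds are basic. *Except in the proofs of Theorems A and B, $M$ is basic from now on.*

**Lemma 1.** *If $u$ is continuous, psh and nonconstant, and $-Ce^{Cr^2}\le u\le C(1+r)$, then $P_tu$ is strictly psh for all small $t>0$.*

*Proof.* By (T3) and irreducibility, $w=P_tu$ is strictly psh or pluriharmonic. In the second case, the linear upper bound and the gradient estimate show that $|\partial w|^2$ is bounded. This function is psh, because $\partial w$ is holomorphic and $BK\ge0$. Hence it is constant. Bochner's formula makes $\nabla w$ parallel, so $\nabla w=0$. This is impossible for small $t$, since $P_tu\to u$. ∎

## 3. A weight and its holomorphic functions

Let $K=\overline{B_3}$.

**Lemma 2.** *There is a $1$-Lipschitz psh function $\varphi\ge0$ with $\varphi(p)=0$ and $\max_K\varphi=1$ such that*
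$$P_t\varphi\le\varphi+2nt,\qquad dd^c\varphi\le C\omega,\qquad (dd^c\varphi)^n=0\ \text{ on } M\setminus K.$$

*Proof.* Let $\rho=\sqrt{1+r^2}-1$. For $a>3$ and $0\le\epsilon\le1$ put $Q=\min(\rho,a+\epsilon\rho)$. Then $|\nabla Q|\le1$ and $\Delta Q\le2n$ weakly. Hence, for $\lambda>0$,
$$P_tQ\le Q+2nt,\qquad P_te^{\lambda Q}\le e^{(2n\lambda+\lambda^2)t}e^{\lambda Q}.$$
Let $G$ be the supremum of all continuous psh functions $\psi\le Q$. It suffices to use those with $\psi\ge0$.

For such $\psi$, apply (T3) on $M\times\mathbb C$ to $e^{\lambda\psi+\operatorname{Re}z}$. We find that $e^{\operatorname{Re}z}P_te^{\lambda\psi}$ is psh, which means that $\log P_te^{\lambda\psi}$ is psh. Therefore
$$G\ge\lambda^{-1}\log P_te^{\lambda\psi}-(2n+\lambda)t.$$
Put $t=\kappa/\lambda$ and let $\lambda\to\infty$. The heat kernel lower bound gives
$$G(x)\ge\psi(y)-\frac{d(x,y)^2}{4\kappa}-\kappa .$$
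Taking $\kappa=d(x,y)/2$ shows that $G$ is $1$-Lipschitz. Thus $G$ is psh. Also $P_tG-2nt$ is psh and at most $Q$, so $P_tG\le G+2nt$.

Fix $a$. The function $G$ is increasing and concave in $\epsilon$, so $\max_KG$ is continuous for $\epsilon\in(0,1]$. As $\epsilon\downarrow0$, $G$ decreases to a bounded psh function vanishing at $p$, hence to $0$. For $\epsilon=1$ we have $G\ge b-1$, where $b$ is the Busemann function of a ray from $p$, which is psh [Wu]. In that case $\max_KG\ge2$. So we can choose $\epsilon$ with $\max_KG=1$.

The Lipschitz bound now gives $G\le r-2<\rho=Q$ on $\{3<r<a\}$. Solving the Dirichlet problem on small balls and using the maximality of $G$ gives $(dd^cG)^n=0$ there.

Let $\varphi$ be a locally uniform subsequential limit as $a\to\infty$. The inequality $P_t\varphi\le\varphi+2nt$ gives $\Delta\varphi\le2n$, and so $dd^c\varphi\le C\omega$. ∎

By Lemma 1, fix $t_0>0$ such that $v=P_{t_0}\varphi$ is strictly psh. Then $\varphi\le v\le\varphi+C$ and $|\nabla v|\le1$. For real $k>0$ define
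$$H_k=H(k\varphi)=H(kv),\qquad W_k=\{f\in\mathcal O(M):|f|^2e^{-k\varphi}\text{ is bounded}\},\qquad \mathcal R=\bigcup_kW_k.$$
We do not yet know that $\varphi$ is proper. The following maximum principle holds regardless.

**Lemma 3.** *If $f$ is holomorphic and $|f|^2e^{-k\varphi}\in L^s(M)$ for some $0<s\le\infty$, then*
$$|f|^2\le e^{k\varphi}\max_K|f|^2 .$$
*In particular, $H_k\subset W_k$ and $\dim W_k\le C(1+k)^n$.*

*Proof.* Put $a=\log|f|^2-k\varphi$. Since $\varphi\geq0$, it suffices to show $a\le\max_Ka$. Suppose instead that $a(x)>\max_Ka$.

By (T4), choose $g=(g_0,\dots,g_n)\in H_l^{n+1}$ with $g_0(x)\ne0$ and with the $g_i/g_0$ forming coordinates at $x$. Put $b=\log|g|^2-l\varphi$. For large $N$ we can choose $c$ with
$$\max_K(Na+b)<c<(Na+b)(x).$$
Set
$$\Phi=(Nk+l)\varphi,\qquad w=(Na+b-c)^+,\qquad u=\Phi+w .$$
Then $u$ is continuous and psh, being a maximum of psh functions. Since $w=0$ on $K$, we have $w\,(dd^c\Phi)^n=0$.

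We claim that $\int w^m<\infty$ for every integer $m\ge1$. Indeed $w\le N(a-c_1)^++(b-c_2)^+$ whenever $Nc_1+c_2=c$. The function $e^b$ is integrable, and either $e^{sa}$ is integrable or we can take $c_1=\sup a$.

Let $T$ be a product of $n-1$ factors chosen from $dd^cu$, $dd^c\Phi$ and $\omega$. For a cutoff $\chi$, integration by parts and Cauchy–Schwarz give
$$\int\chi^2w^m\,dd^cw\wedge T\le\frac1m\int w^{m+1}d\chi\wedge d^c\chi\wedge T .$$
Consequently, if $\int w^{m+1}\omega\wedge T<\infty$, then
$$\int w^m\,dd^cu\wedge T\le\int w^m\,dd^c\Phi\wedge T.\tag{1}$$
Since $dd^c\Phi\le C\omega$, induction on $j$ shows that $\int w^m(dd^cu)^j\wedge\omega^{n-j}<\infty$ for all $j$ and all $m\ge1$. So (1) applies to every $T$. Using it $n$ times gives
$$\int w\,(dd^cu)^n\le\int w\,(dd^c\Phi)^n=0.$$
But near $x$ we have $w>0$, and $u$ is smooth and strictly psh. This is a contradiction.

For $0\neq f\in W_k$ we now have $\sup_{B_6}|f|\le e^{3k}\sup_{B_3}|f|$. By (T2), $\operatorname{ord}_pf\le3k/\log2$. Counting jets at $p$ gives the dimension bound. ∎

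Thus the ring $\mathcal R$ separates points and supplies local coordinates. Fix $F=(f_1,\dots,f_n)\in\mathcal R^n$ with $\sigma=df_1\wedge\dots\wedge df_n\not\equiv0$, and put $J=|\sigma|$. The gradient estimate gives $|dF|+J\le Ce^{C\varphi}$. Also $dd^c\log J^2\ge\mathrm{Ric}\ge0$.

Apply (T4) to the weight $kv+(2n-1)\log J^2$, with $k$ large, on a ball whose closure avoids $\{J=0\}$. We obtain a holomorphic function $h\not\equiv0$ with
$$\int|h|^2J^{2-4n}e^{-k\varphi}<\infty.\tag{2}$$
It follows that $h\in H_{k'}$ for some $k'$, and that $h/\sigma$ is a holomorphic anticanonical section. The function $h$ controls the collapsing of unit balls.

**Lemma 4.** *For each $A$ there is $c>0$ such that $\operatorname{vol}B(y,1)\ge c|h(y)|^{4n+4}$ whenever $\varphi(y)\le A$.*

*Proof.* On $B(y,1)$, the quantities $\varphi$, $|h|$, $|dh|$ and $|dF|$ are bounded in terms of $A$. Suppose $\eta=|h(y)|>0$. For a suitable $\epsilon=c\eta<1$ we have $|h|\ge\eta/2$ on $B=\overline{B(y,\epsilon)}$. So $J\ne0$ on $B$, and (2) gives $\int_BJ^{2-4n}\le C\eta^{-2}$.

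Lift each Euclidean ray from $F(y)$ through $F$, starting at $y$, until it first reaches $\partial B$. This happens in bounded time because $F(B)$ is bounded. Each lift has length at least $\epsilon$ and speed at most $C/J$. Together the lifts form a section $S$ of $F$ over a bounded star-shaped domain $\Omega$. Integrate over directions and apply Hölder's inequality:
$$\epsilon\le C\int_\Omega \frac{J(S(z))^{-1}}{|z-F(y)|^{2n-1}}\,d\lambda(z)\le C\Big(\int_\Omega (J\circ S)^{-2n-1}d\lambda\Big)^{1/(2n+1)}.$$
The real Jacobian of $F$ is a constant multiple of $J^2$. Changing variables and using Cauchy–Schwarz,
$$\eta^{2n+1}\le C\int_BJ^{1-2n}\le C\eta^{-1}(\operatorname{vol}B)^{1/2}.\qquad∎$$

## 4. The weight is proper

**Proposition 5.** *The function $\varphi$ is proper. Hence $v$ is a strictly psh exhaustion, and $M$ is Stein.*

*Proof.* Suppose $x_j\to\infty$ and $\varphi(x_j)\le A$. We will define an order of vanishing along this sequence, and show that its largest ratio to the degree $k$ can always be improved.

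**Step 1: an order of vanishing.** Put $|f|_j=\sup_{B(x_j,1)}|f|$. This is bounded in $j$ for each $f\in\mathcal R$. Lemma 4 and the mean value inequality give
$$|f|_j^2\le C\,|h|_j^{-4n-4}\int_{B(x_j,2)}|f|^2.\tag{3}$$
Fix a coordinate ball $U$ centred at $p$. Choose $k_0$ such that $h\in H_{k_0}$ and $k_0\,dd^cv\ge A_U\omega$ on $U$. Taking $f=h$ in (3) shows that $|h|_j\to0$.

From now on, limits in $j$ are taken along a fixed nonprincipal ultrafilter. For each nonzero $g\in W_{k_0}$ with $|g|_j\to0$, consider the linear subspace
$$Z_g=\{f\in W_{k_0}:\ \log|f|_j/\log|g|_j\to+\infty\}.$$
If $0\ne g'\in Z_g$, then $|g'|_j\to0$ and $Z_{g'}\subsetneq Z_g$. Since $W_{k_0}$ is finite-dimensional, we can choose $g$ with $Z_g=0$. Define
$$N_j=-\log|g|_j^2,\qquad \nu(f)=\lim_j\frac{-\log|f|_j^2}{N_j}\in[0,\infty]\quad(f\in\mathcal R).$$
Each set $\{\nu\ge c\}$ is a linear subspace, and $\nu(g)=1$. On $W_{k_0}\setminus\{0\}$ the function $\nu$ is finite. It takes only finitely many values there, so it is bounded there. Put $C_0=(2n+2)\nu(h)$.

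**Step 2: transferring the vanishing.** Let $0\ne f\in\mathcal R$, let $\ell$ be finite with $0<\ell\le\nu(f)$, and put $\psi=\ell^{-1}\log|f|^2$. We claim that for $t,m>0$ and $k\ge0$,
$$\nu\ge m-C_0\quad\text{on}\quad H(kv+mP_t\psi).\tag{4}$$
This space lies in $\mathcal R$ by Lemma 3.

Let $1<R<R'$ and $\theta=\log R/\log R'$. The function $\psi$ is bounded above on $B(x_j,R')$, uniformly in $j$. So (T2) gives
$$\sup_{B(x_j,R)}\psi\le(1-\theta)\sup_{B(x_j,1)}\psi+C(R').$$
Divide by $N_j$, pass to the limit, and then let $R'\to\infty$. We get $\lim_jN_j^{-1}\sup_{B(x_j,R)}\psi\le-1$ for every $R$.

For a heat kernel centred in $B(x_j,2)$, the mass outside $B(x_j,R)$ tends to $0$ as $R\to\infty$, uniformly in $j$. Also $P_t(\psi^+)\le C$ on $B(x_j,2)$. Hence
$$\lim_jN_j^{-1}\sup_{B(x_j,2)}P_t\psi\le-1.$$
Together with (3), this proves (4).

**Step 3: an extremal sequence.** Define $\delta\in[0,\infty)$ by
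$$1/\delta=\sup\{\nu(f)/k:\ k>0,\ 0\ne f\in W_k\}\in(0,\infty].$$
Choose $q_i\in W_{k_i}$ with $\max_K|q_i|=1$, and finite $\ell_i\in(0,\nu(q_i)]$, such that $\delta_i=k_i/\ell_i\to\delta$. Put $\psi_i=\ell_i^{-1}\log|q_i|^2$ and $\Psi_i=P_1\psi_i$. Lemma 3 gives $\psi_i\le\delta_i\varphi$.

Consider the nonnegative heat solution $P_t(\delta_i\varphi-\psi_i)$. At a point of $K$ where $\psi_i=0$, its value at time $2$ is bounded independently of $i$. The Harnack inequality therefore gives, uniformly in $i$,
$$-Ce^{Cr^2}\le\Psi_i\le\delta_i\varphi+C.$$
The same bounds hold for $P_t\psi_i$ with $t$ near $1$. By interior estimates, a subsequence of $\Psi_i$ converges smoothly on compact sets to a psh function $\Psi\le\delta\varphi+C$.

**Step 4: $\Psi$ is not constant.** Suppose it is, and fix $m>0$. By (T4) there are holomorphic functions $g_i$ with
$$g_i(p)=1,\qquad\int|g_i|^2e^{-k_0v-m\Psi_i}\le C_m.$$
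They form a bounded sequence in one finite-dimensional space $H_k$. By (4), they lie in its subspace $\{\nu\ge m-C_0\}$. A subsequential limit $g_\infty$ lies in the same subspace and satisfies $g_\infty(p)=1$.

Since $\Psi$ is constant, Fatou's lemma gives $g_\infty\in H_{k_0}$. For large $m$, this contradicts the boundedness of $\nu$ on $W_{k_0}\setminus\{0\}$.

**Step 5: counting dimensions.** Since $\Psi$ is nonconstant, (T2) gives $\delta>0$. For small $t>0$, Lemma 1 shows that $P_t\Psi$ is strictly psh. By dominated convergence and interior estimates, $P_{1+t}\psi_i\to P_t\Psi$ smoothly on $\overline U$.

By (T4) there is therefore $c>0$, *independent of $i$*, such that
$$E=H(mP_{1+t}\psi_i)\subset W_{m\delta_i}\quad\text{satisfies}\quad\dim E\ge cm^n$$
for all large $i$ and all large real $m$.

Fix $0<\delta'<\delta$. Nonzero elements of $W_{m\delta'}$ have $\nu\le m\delta'/\delta$, whereas $\nu\ge m-C_0$ on $E$. So $E\cap W_{m\delta'}=0$ for large $m$, and
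$$\dim W_{m\delta_i}\ge\dim W_{m\delta'}+cm^n.$$
By Lemma 3, $\Lambda=\limsup_{k\to\infty}k^{-n}\dim W_k$ is finite. We obtain $\Lambda\delta_i^n\ge\Lambda\delta'^n+c$. Letting $i\to\infty$ and $\delta'\to\delta$ gives $c\le0$, a contradiction. ∎

## 5. Isometries and the proof of Theorem B

**Proposition 6.** *The group of holomorphic isometries of a basic manifold is compact.*

*Proof.* Choose a compactly supported smooth function $0\le\chi\le1$ with $\alpha=\chi\,\mathrm{Ric}\not\equiv0$. The form $\alpha_t=e^{-t\square}\alpha$ has trace $P_t(\operatorname{tr}\alpha)>0$. By (T3) and irreducibility, we can fix $t>0$ with $\alpha_t>0$.

Put $u=\log J^2$. We claim that every holomorphic isometry $\gamma$ satisfies
$$\gamma^*\alpha_t\le dd^cP_tu.\tag{5}$$
Let $u_\epsilon=\log(J^2+\epsilon)$ and $\theta_\epsilon=J^2/(J^2+\epsilon)$. Then $dd^cu_\epsilon\ge\theta_\epsilon\mathrm{Ric}\ge\theta_\epsilon\gamma^*\alpha$. The forms
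$$\beta_s=dd^cP_su_\epsilon-e^{-s\square}(\theta_\epsilon\gamma^*\alpha)$$
solve the Hodge heat equation, with $\beta_0\ge0$. They satisfy $\beta_s\ge-C\omega$, because the first term is semipositive and the second is bounded.

Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $\beta_s$. The curvature term in the evolution of $\lambda_1$ is a positive multiple of $\sum_iR_{1\bar1i\bar i}(\lambda_i-\lambda_1)\ge0$. So $\lambda_1$ is a supersolution of the heat equation in the barrier sense, and it is bounded below. The maximum principle, with barrier $\rho+(2n+1)s$, gives $\lambda_1\ge0$. Letting $\epsilon\to0$ proves (5).

We have $P_tu\le k\varphi+C$ for some $k$. By Proposition 5, the sets $\{(k+1)\varphi-N<P_tu\}$ are relatively compact, and they exhaust $M$ as $N\to\infty$. The comparison principle [BT] gives
$$\int_M(dd^cP_tu)^n\le(k+1)^n\int_K(dd^c\varphi)^n<\infty.$$
By (5), each translate of $B_1$ carries at least $\int_{B_1}\alpha_t^n>0$ of this mass. So there is no infinite disjoint family of translates. Hence the orbit of $p$ is bounded, and the group is compact. ∎

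**Proof of Theorem B.** Write the de Rham decomposition as
$$\widetilde M=\mathbb C^k\times M',\qquad M'=N\times M_1\times\dots\times M_l,$$
where $N$ is compact and each $M_i$ is basic. By [Mo2], $N$ is biholomorphic to a Hermitian symmetric space. Proposition 5 now gives (2).

The holomorphic isometry group $G$ of $M'$ contains the product of those of its factors with finite index. So $G$ is compact by Proposition 6. The deck group $\Gamma$ is discrete in $\operatorname{Isom}(\mathbb C^k)\times G$. Hence its projection to $\operatorname{Isom}(\mathbb C^k)$ has finite kernel and discrete image.

By Bieberbach's theorem [R, §5.4], the image is finitely generated and virtually abelian, and acts cocompactly on an invariant real affine subspace $L$. A finitely generated finite-by-abelian group is virtually abelian. This gives (3).

Let $v_i\ge0$ be the exhaustion of $M_i$ from Proposition 5, and let $\bar v$ be the average of $\sum v_i$ over $G$. Then $\bar v$ is an exhaustion of $M'$. The function
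$$\sqrt{1+d(z,L)^2}+\bar v$$
on $\widetilde M$ is smooth, psh, Lipschitz and $\Gamma$-invariant. It descends to an exhaustion of $M$, which gives (1). ∎

## 6. An affine model

We return to a basic manifold $M$. Put $M_h=\{h\ne0\}$.

The ring $\mathcal R$ has countable dimension. It is integrally closed, since a meromorphic root of a monic polynomial over $\mathcal R$ is holomorphic and is $O(e^{C\varphi})$.

Its fraction field is finite over $\mathbb C(F)$. Indeed, suppose $s$ elements of $\mathcal R$ are linearly independent over $\mathbb C(F)$. Multiplying them by monomials in $F$ gives $\liminf k^{-n}\dim W_k\ge cs$, with $c>0$ depending only on $F$. So Lemma 3 bounds $s$.

Consequently every finite subset of $\mathcal R$ lies in a finitely generated normal subalgebra $\mathcal A\subset\mathcal R$ with the same fraction field. Put $Y=\operatorname{Spec}\mathcal A$, and let $\pi:M\to Y$ be the evaluation map.

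**Lemma 7.** *If $\mathcal A$ is large enough, then $\pi$ maps $M_h$ biholomorphically onto $Y_h=\{h\neq0\}\subset Y$.*

*Proof.* Let $x$ be a point such that $F(x)$ is a regular value of $F$. Such points are dense. Put $s=F-F(x)$. Since $M$ is Stein, the Ohsawa–Takegoshi–Manivel theorem [D2] gives, for each $k>0$, a holomorphic $n$-form $\tau$ with
$$\tau(x)=\sigma(x),\qquad\int\frac{|\tau|^2e^{-kv}}{(1+|s|^2)^{n+1}}\le C_ne^{-kv(x)}.$$
To apply the theorem, view $s$ as a section of the trivial rank $n$ bundle with metric $e^{-2}(1+|s|^2)^{-1}|\cdot|^2$. Use the weight $kv+(n+1)\log(1+|s|^2)$, and prescribe the value zero at the other zeros of $s$.

For some constant $b$ we have $(1+|s|^2)^{n+1}\le Ce^{b\varphi+b\varphi(x)}$. Take $k=b+2$ and put $g_x=h\tau/\sigma$. This is a holomorphic function. By (2), the bound $J\le Ce^{C\varphi}$ and Cauchy–Schwarz,
$$g_x(x)=h(x),\qquad\int|g_x|e^{-k'\varphi}\le Ce^{-\varphi(x)},$$
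with $k'$ and $C$ independent of $x$.

By Lemma 3, the holomorphic functions for which this integral is finite form a finite-dimensional subspace of $\mathcal R$. Let $g_1,\dots,g_N$ be a basis. Expanding $g_x$ in this basis, and using continuity in $x$, gives
$$e^{\varphi}|h|\le C\sum|g_i|\quad\text{on }M.$$
So if $\mathcal A$ contains $h$ and the $g_i$, then $\pi:M_h\to Y_h$ is proper. Since $M$ is Stein, this map is finite, and hence surjective.

Outside countably many hypersurfaces of $Y$, every element of $\mathcal R$ is regular. Since $\mathcal R$ separates points, the fibres there are single points. A finite map of degree one onto a normal space is biholomorphic. ∎

**For the rest of this section, $n=2$.** Let $f\not\equiv0$ be holomorphic with $|f|\le Ce^{Cr}$. At a point where $f\ne0$, the inequality $P_t\log|f|\ge\log|f|$ gives $P_t\big|\log|f|\big|\le C\sqrt t$ for $t\ge1$. The Gaussian lower bound then gives
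$$\int_{B_R}\big|\log|f|\big|\le CR\operatorname{vol}B_R\qquad(R\ge1).\tag{6}$$

**Lemma 8.** *For such $f$, every irreducible component $Z$ of $\{f=0\}$ has class zero in $H^2(M,\mathbb R)$.*

*Proof.* The Poincaré–Lelong formula, (6) and the cutoffs of (T1) give
$$\operatorname{area}(Z\cap B_R)\le CR^{-1}\operatorname{vol}B_R\qquad(R\ge1).\tag{7}$$

The Weitzenböck curvature term is nonnegative on forms of degrees $1$ and $2$. On $1$-forms and on forms of types $(2,0)$ and $(0,2)$, this follows from $\mathrm{Ric}\ge0$. On a real $(1,1)$-form with eigenvalues $\lambda_1,\lambda_2$, the term is a positive multiple of $R_{1\bar12\bar2}(\lambda_1-\lambda_2)^2$. Hence $|e^{-t\square}\beta|\le P_t|\beta|$ in these degrees [HSU].

Let $\beta$ be a smooth, closed, compactly supported $2$-form. Then
$$\beta-e^{-t\square}\beta=d\int_0^te^{-s\square}d^*\beta\,ds .$$
Both $e^{-t\square}\beta$ and the primitive on the right have Gaussian decay. By (7), Stokes' theorem with cutoffs gives $\int_Z\beta=\int_Ze^{-t\square}\beta$. For $t\ge1$, summing over dyadic annuli and using (7),
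$$\Big|\int_Z\beta\Big|\le\frac{C}{\operatorname{vol}B_{\sqrt t}}\int_Ze^{-r^2/Ct}\le\frac C{\sqrt t}.$$
So $\int_Z\beta=0$, and Poincaré duality finishes the proof. ∎

**Proposition 9.** *A basic surface is biholomorphic to a smooth affine surface whose regular functions satisfy $|f|\le Ce^{Cr}$.*

*Proof.* Small meridians around the irreducible components of $\{h=0\}\subset M$ are linearly independent in $H_1(M_h,\mathbb R)$. Indeed, a nontrivial relation could be capped off to a $2$-cycle in $M$ having nonzero intersection with some component. That would contradict Lemma 8. Since $M_h$ is an affine variety, there are only finitely many components.

Enlarge $\mathcal A$ so that $\pi$ is nonconstant on each component. Then $\pi$ has discrete fibres, so it is open, because $Y$ is normal of the same dimension. It is injective over the dense set $Y_h$, hence injective everywhere. By normality, it identifies $M$ with an open subset of $Y$ in the classical topology. The complement lies in the curve $\Sigma=\{h=0\}\subset Y$.

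Let $\Sigma_1$ be a component of $\Sigma$ that meets $M$. Remove from it the singular points of $Y$ and of the reduced curve $\Sigma$. What remains is a connected curve $\Sigma_1^\circ$.

Suppose $M\cap\Sigma_1^\circ$ has a boundary point $y$ in $\Sigma_1^\circ$. In a small bidisc about $y$, the set $M$ contains the complement of $\Sigma_1$ and some points of $\Sigma_1$. By Hartogs' theorem, every holomorphic function on $M$ extends across $y$. This is impossible because $M$ is Stein. So $\Sigma_1^\circ\subset M$.

Thus $Y\setminus M$ is a union of components of $\Sigma$ and finitely many points. It has no isolated points, again by Steinness and extension on normal spaces. By Nagata's theorem [Na], the complement of a curve in a normal affine surface is affine. So $M$ is affine.

A regular function on $M$ has the form $f=g/h^m$ with $g\in\mathcal A$. Apply (6) to $g$ and $h$, and the mean value inequality to $\log^+|f|$. This gives $\log^+|f|\le C(1+r)$. ∎

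## 7. The Euler characteristic

**Proposition 10.** *A basic surface, with the affine structure above, has logarithmic Kodaira dimension $-\infty$ and $b_i=0$ for all $i>0$. In particular, $\chi(M)=1$.*

*Proof.* We first show that $\operatorname{vol}B_R\ge cR^2$ for large $R$, following Chen and Zhu [CZ]. Let $\zeta$ be a cutoff for $B_R\subset B_{2R}$. Since $|\nabla v|\le1$, two integrations by parts give
$$0<\int_{B_1}(dd^cv)^2\le\int\zeta^2(dd^cv)^2\le\frac CR\int\zeta\,dd^cv\wedge\omega\le\frac C{R^2}\operatorname{vol}B_{2R}.$$

Choose a closed algebraic embedding $\iota:M\to\mathbb C^N$. Choose a smooth projective compactification $X$, with simple normal crossing boundary $D$, on which $\iota$ extends to a morphism to $\mathbb P^N$. The hyperplane at infinity pulls back to a divisor with support $D$, and $|\iota|\le Ce^{Cr}$. So, in finitely many charts covering $D$, the coordinates defining $D$ satisfy $|z_i|\ge e^{-CR}$ on $B_R$.

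Suppose $0\ne\eta\in H^0(X,m(K_X+D))$ with $m\ge1$. The measure $|\eta|^{2/m}dV$ does not depend on the metric. In these charts its density is at most $C\prod|z_i|^{-2}$, with the product taken over the coordinates defining $D$. Hence
$$\int_{B_R}|\eta|^{2/m}\le CR^2\le C\operatorname{vol}B_R.$$
The function $|\eta|^{2/m}$ is psh because $\mathrm{Ric}\ge0$. It is bounded by the mean value inequality, and so constant by (T2). This forces $\mathrm{Ric}\equiv0$, a contradiction. Thus $\bar\kappa(M)=-\infty$.

By Theorem B(3), $b_1=0$. An affine surface has the homotopy type of a finite $2$-complex, so $b_3=b_4=0$.

It remains to treat $b_2$. In Deligne's mixed Hodge structure on $H^2(M)$ [De], the possible types $(a,b)$ have $a,b\le2$ and $a+b\ge2$. The second step of the Hodge filtration is $H^0(X,K_X+D)=0$. By Hodge symmetry, only type $(1,1)$ occurs. So $H^2(M)$ is pure of weight two, and $H^2(X,\mathbb Q)\to H^2(M,\mathbb Q)$ is onto.

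Since $H^0(X,K_X)=0$, the group $H^2(X,\mathbb Q)$ is spanned by algebraic curves. Every algebraic curve in $M$ lies in the zero set of a nonzero regular function. By Proposition 9 and Lemma 8, its class vanishes. Hence $b_2=0$. ∎

**Proof of Theorem A.** Suppose first that $\widetilde M$ is irreducible. Then $M$ and $\widetilde M$ are both basic, and $\pi_1(M)$ is finite by Theorem B. We now apply Esparza's argument. By Proposition 10 and multiplicativity of the Euler characteristic,
$$1=\chi(\widetilde M)=|\pi_1(M)|\,\chi(M)=|\pi_1(M)|.$$
So $M$ is simply connected. It has the homotopy type of a finite $2$-complex with $b_2=0$, so it is contractible. By the theorem of Fujita, Miyanishi and Sugie [Mi, Ch. 3], a smooth contractible affine surface with $\bar\kappa=-\infty$ is isomorphic to $\mathbb C^2$. Hence $M\cong\mathbb C^2$.

Otherwise, $\widetilde M$ is a product of two complete simply connected Riemann surfaces of nonnegative curvature. By (T2), neither is the disc. Since $\widetilde M$ is noncompact, it is $\mathbb C\times\mathbb C$ or $\mathbb P^1\times\mathbb C$.

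If neither factor is flat, the deck group is finite by Theorem B. Its elements preserve the product structure, up to exchanging the factors. On $\mathbb C\times\mathbb C$ they are therefore affine maps of finite order. On $\mathbb P^1\times\mathbb C$ they are products of automorphisms of finite order. In both cases each element has a fixed point, so the deck group is trivial. ∎

## References

* [BT] E. Bedford, B. A. Taylor, Invent. Math. 37 (1976), 1–44; Acta Math. 149 (1982), 1–40.
* [CC] J. Cheeger, T. Colding, *Lower bounds on Ricci curvature and the almost rigidity of warped products*, Ann. of Math. 144 (1996).
* [CZ] B.-L. Chen, X.-P. Zhu, *Volume growth and curvature decay of positively curved Kähler manifolds*, Q. J. Pure Appl. Math. 1 (2005).
* [D1] J.-P. Demailly, *Complex Analytic and Differential Geometry*.
* [D2] J.-P. Demailly, *On the Ohsawa–Takegoshi–Manivel $L^2$ extension theorem*, Progr. Math. 188 (2000).
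* [D3] J.-P. Demailly, *Mesures de Monge–Ampère et caractérisation géométrique des variétés algébriques affines*, Mém. Soc. Math. France 19 (1985).
* [De] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).
* [DPS1] V. Datar, V. P. Pingali, H. Seshadri, *Uniformisation of complete Kähler surfaces with positive sectional curvature*, arXiv:2604.11220.
* [DPS2] V. Datar, V. P. Pingali, H. Seshadri, *Positive bisectional curvature, Ricci mass, and the fundamental group*, arXiv:2610.09989.
* [E] C. Esparza, *Shrinking gradient Kähler–Ricci solitons are simply-connected*, arXiv preprint, March 2025.
* [HSU] H. Hess, R. Schrader, D. Uhlenbrock, *Domination of semigroups and generalization of Kato's inequality*, Duke Math. J. 44 (1977).
* [JW] J. Wu, *Conditional uniformization of Kähler surfaces*, arXiv:2609.18506.
* [L1] G. Liu, *Three circle theorems on Kähler manifolds and applications*, arXiv:1308.0710; published in Duke Math. J. 165 (2016).
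* [L2] G. Liu, *On Yau's uniformization conjecture*, Camb. J. Math. 7 (2019).
* [Li] P. Li, *Geometric Analysis*, Cambridge University Press, 2012.
* [Mi] M. Miyanishi, *Open Algebraic Surfaces*, CRM Monograph Series 12, AMS, 2001.
* [Mo1] N. Mok, *An embedding theorem of complete Kähler manifolds of positive bisectional curvature onto affine algebraic varieties*, Bull. Soc. Math. France 112 (1984).
* [Mo2] N. Mok, *The uniformization theorem for compact Kähler manifolds of nonnegative holomorphic bisectional curvature*, J. Differential Geom. 27 (1988).
* [Na] M. Nagata, *A treatise on the 14-th problem of Hilbert*, Mem. Coll. Sci. Univ. Kyoto 30 (1956).
* [NT] L. Ni, L.-F. Tam, *Plurisubharmonic functions and the structure of complete Kähler manifolds with nonnegative curvature*, J. Differential Geom. 64 (2003).
* [R] J. Ratcliffe, *Foundations of Hyperbolic Manifolds*, Springer GTM 149.
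* [Wu] H. Wu, *An elementary method in the study of nonnegative curvature*, Acta Math. 142 (1979).
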